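# A Few Comparisons Go a Long Way: Minor-Free Digraphs Have Logarithmic Reachability Labels

Claude

*Autonomous unpublished manuscript*

**Abstract.** A reachability labeling gives each vertex of a digraph a bit string, so that two strings suffice to tell whether one vertex reaches the other. We consider digraphs that exclude a fixed minor and describe their reachability relations through monotone maps and trees. We prove that (i) every binary relation of bounded twin-width is a union of boundedly many relations of bounded clique-width, and (ii) minor-free digraphs have reachability labels of $O(\log n)$ bits, which is asymptotically optimal. It also follows that posets of bounded twin-width have bounded Boolean dimension, and that posets with minor-free cover graphs have Boolean dimension $O(\log\log n)$.

## 1 Introduction

Reachability is the most basic query on a directed graph. In a rooted tree, it is answered by comparing preorder and postorder numbers, so $O(\log n)$ bits per vertex suffice. General digraphs require linearly many bits per vertex. It is natural to ask how far the behavior of trees extends:

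> *Does every proper minor-closed class of graphs, with edges directed arbitrarily, admit reachability labels of $O(\log n)$ bits?*

Already the planar case is posed as an open problem in [12] and [3]. We show that the answer is yes for every such class.

Our starting point is an idea of Bollig, Fortin, and Gastin [4] on message sequence charts. Because channels are FIFO, the image of an event under one of their path relations is an interval with monotone endpoints, intersected with a set that does not depend on the event. This allows quantifiers over intermediate events to be removed. In a disc, the crossing of paths plays the role of FIFO. It lets us replace transitive closure by first-order formulas over monotone maps and trees. The work divides into two parts:

- (i) Turn such formulas into boundedly many comparisons of numbers.
- (ii) Reduce reachability in almost-embeddable digraphs to such formulas.

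For (i), we prove a decomposition theorem for all relations of bounded twin-width. In (ii), a major obstacle is that a path may enter and leave a vortex arbitrarily often. The graph minor structure theorem then yields the labels.

**Related Work.** Thorup [23] gave labels of $O(\log^2 n)$ bits for planar digraphs. Holm, Rotenberg, and Thorup [16] obtained a linear-space oracle for them, which is not a labeling. Oracles of subquadratic size for minor-free digraphs appear in [20].

Logarithmic labels follow from bounded Boolean dimension. This is known for bounded treewidth [12], for posets of bounded clique-width [17], and for planar cover graphs with a unique minimal element [3]. We use the last two results. Joret, Micek, Pilipczuk, and Walczak [17] suggest that Boolean dimension may be bounded for cover graphs from any proper minor-closed class. We prove the labeling consequence of that statement. For the dimension itself, we obtain only $O(\log\log n)$.

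Fortin [13] extended the method of [4] to arbitrary interval-preserving relations. Our layers come from [23, 22], and our shadows are a variant of those in [19, 3, 2].

**Outline.** Section 2 fixes terminology and states the main theorem. Section 3 treats twin-width. Sections 4 and 5 treat planar and almost-embeddable digraphs. Section 6 constructs the labels and derives the dimension bounds.

## 2 Preliminaries

Graphs are finite, and a *dag* is an acyclic digraph. Paths are directed unless stated otherwise, while connectivity and minors refer to the underlying graph. We write $a\leadsto b$ if there is a path, possibly of length zero, from $a$ to $b$. *Bounded* means bounded in terms of the fixed parameters, such as the excluded minor, independently of the size of the instance.

### 2.1 Comparisons

A *comparison* on $A\times B$ is a relation $f(a)\le g(b)$, where $f$ and $g$ take values in a linear order. The *cost* of $R\subseteq A\times B$ is the least number of comparisons of which $R$ is a Boolean combination.

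Bounded cost is preserved by converse, by bounded Boolean combinations, and by applying partial functions to either argument. Unary tests, equality, interval membership, and ancestry in a tree have bounded cost. So does any union of relations of bounded cost on pairwise disjoint sets.

If $Q$ is a path, then "some path from $a$ to $b$ meets $Q$" is a comparison in a dag: compare the first vertex of $Q$ reached by $a$ with the last one reaching $b$. Hence, when bounding the cost of reachability, we may delete boundedly many paths, and in particular boundedly many vertices.

**Lemma 1.** *Let $\pi$ map $A$ and $B$ to the nodes of a rooted tree. For each node $t$, let $R_t$ be a relation of bounded cost between $A$ and the children of $t$. Then the following relation has bounded cost: $\pi(b)$ lies in the subtree of a child $c$ of $\pi(a)$, and $(a,c)\in R_{\pi(a)}$.*

*Proof.* First test that $\pi(a)$ is a proper ancestor of $\pi(b)$. For each $i$, sort the children of every node $t$ by their value in the $i$-th comparison of $R_t$, and number the tree in preorder. That comparison becomes a comparison between the number of $\pi(b)$ and a threshold depending on $a$. The truth table to apply is one of boundedly many and depends only on $a$. ∎

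The *Boolean dimension* of a poset is the least number of linear orders on its elements such that the relative positions of $a$ and $b$ in them determine whether $a\le b$. It is an upper bound on the cost.

### 2.2 Twin-Width and Tame Relations

Consider a set $V$ with some binary relations. Two disjoint sets $X,Y\subseteq V$ are *linked* if some relation is nonconstant on $X\times Y$ or on $Y\times X$. The *twin-width* is at most $k$ if there are partitions $\mathcal P_0,\dots,\mathcal P_{n-1}$, from the singletons to $\{V\}$, such that each step merges two parts and each part is linked to at most $k$ others.

A relation has *clique-width* at most $c$ if it can be built from single vertices, using $c$ labels, by disjoint union, relabeling, and adding all arcs from one label to another.

**Fact 2.**

1. *A linearly ordered structure with boundedly many binary relations has bounded twin-width iff, for some bounded $N$, none of its relations has a rank-$N$ division [8]. This is a division of the matrix, by $N$ row intervals and $N$ column intervals, into zones of rank at least $N$.*
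2. *Bounded twin-width is preserved by adding boundedly many unary predicates and first-order definable binary relations, for formulas of bounded size [6].*
3. *Graphs of bounded twin-width and bounded clique number have bounded chromatic number [7].*
4. *Relations defined by a fixed MSO formula in colored trees have bounded clique-width [10], hence bounded twin-width [6].*
5. *Posets of bounded clique-width have bounded Boolean dimension [17]. So do posets with a planar cover graph and a unique minimal element [3].*

A relation between linearly ordered sets is *tame* if, together with the orders, it has bounded twin-width. By Fact 2(1), boundedly many tame relations on the same ordered sets are jointly tame. By Fact 2(2), whatever is first-order definable from them is tame, and an order may be replaced by a definable one.

An *$N$-grid* is a division as above into nonempty zones. Relations without large grids are tame. This covers monotone partial maps, which have no 2-grid. It also covers sets of *noncrossing chords*, that is, pairs $x\le y$ no two of which satisfy $x<x'<y<y'$. These have no 3-grid. Finally, a block-diagonal relation with uniformly tame blocks is tame: contract the blocks separately, and then merge them in order.

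### 2.3 Excluded Minors

A *vortex of width $k$* on vertices $\omega_1,\dots,\omega_n$ is a graph with a path decomposition $B_1,\dots,B_n$ such that $\omega_i\in B_i$ and $|B_i|\le k$.

A graph is *$k$-almost-embeddable* if, after deleting at most $k$ vertices, it is the union of a graph $G_0$ drawn on a surface of Euler genus at most $k$ and at most $k$ disjoint vortices. Each vortex shares exactly its vertices $\omega_i$ with $G_0$. They lie in order on the boundary of a disc whose interior avoids $G_0$, and these discs are disjoint.

**Fact 3** [21, 18]. *For every $h$ there is $k$ such that every $K_h$-minor-free graph has a tree decomposition whose torsos are $k$-almost-embeddable. Conversely, $k$-almost-embeddable graphs exclude a clique minor of bounded size.*

Here a *torso* is the graph induced by a bag, with its intersection with each neighboring bag made a clique. These intersections thus have bounded size.

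**Theorem 4.** *For every $h$, the vertices of any $n$-vertex $K_h$-minor-free digraph can be given labels of $O_h(\log n)$ bits such that a decoder, depending only on $h$, decides $a\leadsto b$ from the labels of $a$ and $b$.*

The bound is optimal, since the vertices of a path need distinct labels. Most of the proof, in Sections 3 to 5, goes into the following statement.

**Proposition 5.** *Reachability in $k$-almost-embeddable dags has bounded cost.*

## 3 From Twin-Width to Comparisons

**Theorem 6.** *For every $k$ there is $c$ such that every irreflexive relation $R$ of twin-width at most $k$ is a disjoint union of at most $c$ relations of clique-width at most $c$.*

*Proof.* Fix witnessing partitions. Let $d_\tau(u,v)$ be the distance between the parts of $u$ and $v$ in the graph of links on $\mathcal P_\tau$. It is nonincreasing in the *time* $\tau$. For $\tau\ge1$, choose a vertex $v_\tau$ in the part created at time $\tau$, and put
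$$Z_\tau=\{u\mid d_\tau(u,v_\tau)\le1\},\qquad Z_\tau^+=\{u\mid d_\tau(u,v_\tau)\le3\}.$$

A pair $a\ne b$ is *settled* at the first time $\tau$ with $d_\tau(a,b)\le1$. One of $a,b$ then lies in the new part, so both lie in $Z_\tau$. Their parts in $\mathcal P_{\tau-1}$ are distinct and not linked. Thus the pairs of $R$ settled at $\tau$ form a union of products of parts of $\mathcal P_{\tau-1}$ contained in $Z_\tau$.

We color the times twice, and split $R$ according to the colors of the settling time.

**Claim 7.** *The times have a bounded coloring with the following property. If $\rho<\sigma<\tau$, the times $\sigma,\tau$ have the same color, and $Z_\rho$ meets both $Z_\sigma$ and $Z_\tau$, then $Z_\sigma$ meets $Z_\tau$.*

*Proof of Claim 7.* Say that $\sigma<\tau$ *conflict* if $Z_\tau$ meets $Z_\sigma^+$ but not $Z_\sigma$. As $Z_\rho$ has $d_\sigma$-diameter at most 2, a proper coloring of the conflict graph suffices. We apply Fact 2(3).

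Consider a clique with earliest time $\sigma$. The sets $Z_\tau$ of its other members are pairwise disjoint, and each contains one of the boundedly many parts of $\mathcal P_\sigma$ inside $Z_\sigma^+$. So cliques have bounded size.

To bound the twin-width, define a partition of the times for each $\theta$. Times after $\theta$ are singletons. Times $\sigma\le\theta$ are grouped by their *signature*: the set of parts of $\mathcal P_\theta$ meeting $Z_\sigma$, together with the set of parts meeting $Z_\sigma^+$.

A group is not linked to a time $\tau>\theta$, because $Z_\tau$ is a union of parts of $\mathcal P_\theta$. If two groups contain conflicting times, their signatures share a part. Signatures have diameter at most 6, so each shares a part with boundedly many others. Finally, the partition for $\theta+1$ coarsens that for $\theta$. Only the time $\theta+1$ and the boundedly many groups whose signature involves a merged part are affected. Performing these merges one at a time keeps the number of links per part bounded. ∎

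For the second coloring, let $\mu(u,v)$ be the first time at which $u$ and $v$ share a part. Put
$$A_r(v,\theta)=\{\mu(v,u)\mid 0<d_\theta(v,u)\le r\}.$$
These sets have bounded size for fixed $r$, and $|A_2(v,\theta)|\le D:=k^2$. Set $r=2D+2$.

Going backwards in time, give each $t$ one of boundedly many *marks*, different from the marks of all members of $A_r(v_t,t)$. If $t<t'$ belong to $A_r(v,\theta)$, then $t'\in A_r(v,t)=A_r(v_t,t)$. Consequently,

$$\text{the members of any set }A_r(v,\theta)\text{ have distinct marks.}\tag{1}$$

The *profile* of $\tau$ lists, for the members $t$ of $A_2(v_\tau,\tau)$ in increasing order, the mark of $t$ and which of the two parts merged at time $t$ contains $v_\tau$. (At each merge, call one part first and the other second.) There are boundedly many profiles.

**Claim 8.** *Let $\sigma_0<\dots<\sigma_m=\tau$ have the same profile, and suppose that $Z_{\sigma_{i-1}}$ meets $Z_{\sigma_i}$ for all $i$. Then $d_\tau(v_{\sigma_0},v_\tau)\le2D$.*

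*Proof of Claim 8.* We use induction on $m$. Write $u_i=v_{\sigma_i}$ and $t_i=\mu(u_{i-1},u_i)$. Note that $d_{\sigma_i}(u_{i-1},u_i)\le2$. Call $i$ *visible* if $t_i>\tau$. Other steps have $d_\tau$-length zero, so it suffices to show that at most $D$ indices are visible.

For visible $i$, the time $t_i$ belongs to $A_2(u_i,\sigma_i)$. Let $p_i\le D$ be its position in that set. We show that $p_j<p_i$ whenever $i<j$ are consecutive visible indices.

The vertices $u_i$ and $u_{j-1}$ share a part at time $\tau$, so $\mu(u_i,u_j)=t_j$. The induction hypothesis for $\sigma_i,\dots,\sigma_{j-1}$ gives $d_{\sigma_j}(u_i,u_j)\le r$. Hence $t_j\in A_r(u_i,\sigma_j)$.

Let $t$ be the member of $A_2(u_i,\sigma_i)$ at position $p_j$. It has the same mark as $t_j$. If $t>\sigma_j$, then $t\in A_r(u_i,\sigma_j)$, and (1) gives $t=t_j$. Equality of profiles then puts $u_i$ and $u_j$ in the same one of the two parts merged at $t_j$, contradicting $\mu(u_i,u_j)=t_j$. Therefore $t\le\sigma_j\le\tau<t_i$, and $p_j<p_i$. ∎

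Now fix a class of times with the same color and profile. Let the parent of $\sigma$ be the earliest later time $\tau$ of the class with $Z_\sigma\cap Z_\tau\ne\emptyset$, if there is one. By repeated use of Claim 7, every later $\tau$ in the class with this property is an ancestor of $\sigma$.

Let $C_\tau$ be the union of the sets $Z_\sigma$ over the subtree of $\tau$. Incomparable times then have disjoint sets $C_\tau$. By Claim 8, $C_\tau$ meets boundedly many parts of $\mathcal P_{\tau-1}$.

Build these sets from the leaves upwards, labeling each vertex of $C_\tau$ by its part in $\mathcal P_{\tau-1}$. At $\tau$, relabel the sets of the children, take their disjoint union with the missing vertices of $Z_\tau$, and add the pairs of $R$ settled at $\tau$. This is a clique-width construction with boundedly many labels. ∎

**Corollary 9.** *Relations of bounded twin-width, and in particular tame relations, have bounded cost.*

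*Proof.* The diagonal is handled by equality and a unary test. A relation of bounded clique-width on $V$ defines a poset of height at most two on two copies of $V$, again of bounded clique-width. Apply Fact 2(5) to each relation from Theorem 6. ∎

## 4 From Planar Digraphs to Comparisons

### 4.1 Layers and Shadows

Let $G$ be a connected dag with a sink $v_0$. Put $V_0=\{v_0\}$. Let $V_j$ consist of the vertices that reach $V_{j-1}$ if $j$ is odd, and of those reached from $V_{j-1}$ if $j$ is even. Each $V_j$ is connected. The *layers* are $L_0=V_0$ and $L_j=V_j\setminus V_{j-1}$.

An arc between different layers goes from an odd layer to an adjacent even layer. Hence:

(2) Every path not ending in $v_0$ lies in $L_j\cup L_{j+1}$ for some $j\ge1$, and either $j$ is odd and the path starts in $L_j$, or $j$ is even and it ends in $L_j$.

Let $G^j$ be obtained from $G[V_{j+1}]$ by contracting $V_{j-1}$ to a *root*. For odd $j$, the root is a sink, and the other vertices reaching it are exactly those of $L_j$. For even $j$, the same holds with arcs reversed.

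Next, let $G$ be a plane dag with a source $s$ on its outer face. For $s\leadsto z\leadsto b$, let $G[z,b]$ be the subgraph induced by the vertices $v$ with $z\leadsto v\leadsto b$. Its *shadow* $\operatorname{sh}(z,b)$ is the complement of its outer face. We call $b$ *$z$-exposed* if it lies on the boundary of that face.

**Lemma 10.**

1. *The boundary of $\operatorname{sh}(z,b)$ consists of a left and a right path from $z$ to a $z$-exposed vertex $w=\operatorname{top}(z,b)$, and $\operatorname{sh}(z,w)=\operatorname{sh}(z,b)$. In particular, the shadow determines $w$.*
2. *For fixed $z$, the left paths form an out-tree rooted at $z$, and so do the right paths.*
3. *Let $a$ lie in a bounded face of $G[z,b]$, with $a\not\leadsto b$. Every $b'$ reached by $a$ lies in that face. If also $z\leadsto b'$, then $\operatorname{sh}(z,b')\subseteq\operatorname{sh}(z,b)$.*

*Proof.* Assume $z\ne b$, as the other case is trivial. Call a corner of $G[z,b]$ a *switch* if its arcs both enter or both leave its vertex. Each face has at least two switches. Each vertex other than $z,b$ has at least two corners that are not switches. By Euler's formula, this accounts for all corners. So every facial walk consists of two paths with common ends.

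A path from $s$ to $z$ meets $G[z,b]$ only in $z$. Thus $z$ is on the outer face and is the start of its two paths. Both paths belong to $G[z,w]$, which proves the first assertion.

If $u$ is on the left path, the initial segment ending at $u$ lies in $G[z,u]$ and still has the outer face on its left. It is therefore the left path of $G[z,u]$. This proves the second assertion.

For the third, paths from $a$ avoid $G[z,b]$. A path from $z$ to $b'$ consists of an initial segment in $G[z,b]$ and a remainder in the face containing $b'$. So $G[z,b']\subseteq\operatorname{sh}(z,b)$, and the inclusion of shadows follows. ∎

### 4.2 Intervals in a Disc

The next lemma is the interval property of [4], with crossing in place of FIFO.

**Lemma 11.** *Let $M$ be a relation between linear orders. Suppose that $(x,e'),(x',e)\in M$, with $x<x'$ and $e<e'$, implies $(x,e),(x',e')\in M$. Then the partial maps $\min M(x)$ and $\max M(x)$ are monotone, and every nonempty row satisfies*
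$$M(x)=[\min M(x),\max M(x)]\cap\operatorname{range}(M).$$
*In particular, $M$ is tame.*

*Proof.* If $x<x'$ and $\min M(x')<\min M(x)$, the hypothesis puts $\min M(x')$ into $M(x)$, which is absurd. Maxima are symmetric.

Let $\min M(x)<e<\max M(x)$ and $e\in M(x')$. If $x'>x$, apply the hypothesis to $(x,\max M(x))$ and $(x',e)$. If $x'<x$, apply it to $(x',e)$ and $(x,\min M(x))$. In both cases $e\in M(x)$. So $M$ is definable from two monotone maps and a unary predicate. ∎

The *tour* of a rooted tree $T$ in a plane graph lists the corners of $T$, and the other arcs attached to $T$, in the order met when walking around $T$ from its root. The positions belonging to the subtree of a vertex form an interval. These intervals are laminar, so their endpoints are noncrossing chords. Hence ancestry between the vertices at two positions is tame with respect to the tour.

A *disc dag* is a dag drawn in a closed disc that meets the boundary circle only in a set $\Omega$ of sinks. These *terminals* are ordered linearly along the circle. Let $S(a)$ be the set of terminals reached by $a$. Disjoint sets of terminals are *noncrossing* if there are no $e_1<e_2<e_3<e_4$ with $e_1,e_3$ in one set and $e_2,e_4$ in another. The terminal sets of disjoint connected subgraphs are noncrossing.

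**Lemma 12.** *For every disc dag, there are boundedly many tame relations $N_i\subseteq E_i\times\Omega$ and a family of noncrossing sets $\Lambda\subseteq\Omega$ such that each $S(a)$ is a union of boundedly many pieces. Each piece is a row $N_i(x)$ or an interval piece $\Lambda\cap[m,m']$ with $m,m'\in\Lambda$.*

*Proof.* In each component containing a terminal, form the layers from its least terminal $v_0$. The piece $\{v_0\}$ is a row of the identity. Since terminals are sinks, they lie in even layers.

By (2), it remains to describe the set $S_K(a)$ of terminals reached within a component $K$ of $L_j\cup L_{j+1}$, where we may assume $a\in L_j$ if $j$ is odd. Each vertex lies in at most two such $K$. Let $\Lambda_K$ be the terminal set of $K$. For each parity of $j$, these sets are noncrossing.

*Even $j$.* Suppose two terminals of $S_K(a)$ alternate with two of $\Lambda_K\setminus S_K(a)$. Join the former to $a$ by paths in $K$. The latter are reached from the connected set $V_{j-1}$ by paths through $K\cap L_j$. These two connected subgraphs must meet, necessarily in $K$. Then $a$ reaches one of the latter terminals within $K$, a contradiction. So $S_K(a)$ is a cyclic interval of $\Lambda_K$, hence a union of at most two interval pieces.

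*Odd $j$.* Keep only $K$ and $V_{j-1}$. Push the terminals of $V_{j-1}$ other than $v_0$ into the interior, and contract $V_{j-1}$ onto $v_0$. Lemma 10, with arcs reversed and $s=z=v_0$, gives two trees directed towards $v_0$.

Consider a path from $a$ to $\Lambda_K$, and its last vertex $u$ in $L_j$. Then $u$ lies in the union of all paths from $a$ to $v_0$. The rest of the path avoids this union and ends on the circle, so $u$ is on its outer face. Thus $u$ is an ancestor of $w=\operatorname{top}(v_0,a)$ in one of the two trees. Conversely, $a$ reaches all these ancestors.

Fix one of the trees, $T$. An *exit* is an arc from $T$ to $L_{j+1}$. Let $M(x)$ be the set of terminals reached through the exit $x$. Cutting along $T$ gives a disc with the tour of $T$ on one boundary arc and $\Lambda_K$ on the other. Paths from exits avoid $T$, and two such paths with alternating ends share a vertex. So, for the appropriate direction of the tour, Lemma 11 applies to $M$. It follows that the relation
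$$N_K(w)=\bigcup\{M(x)\mid\text{the tail of the exit }x\text{ is an ancestor of }w\text{ in }T\}$$
is tame, where $w$ is represented by one of its corners. The set $S_K(a)$ is the union of two such rows, one for each tree.

It remains to combine the relations $N_K$ over all $K$ with odd $j$, separately for left and right trees. The pairs $(\min\Lambda_K,e)$ with $e\in\Lambda_K$ are noncrossing chords. They define an order $<'$ that lists the sets $\Lambda_K$ one after another, each in its original order. Hence $<$ is tame with respect to $<'$. So is the union of the $N_K$, which is block-diagonal. By Fact 2(1,2), that union is also tame with respect to $<$. ∎

**Lemma 13.** *Let $W\subseteq\Omega\times\Omega$ be tame, and number the pieces of each $S(a)$. For each $i$, the following relation between $a$ and $p\in\Omega$ has bounded cost: some $e$ in the $i$-th piece satisfies $W(e,p)$, and if that piece is an interval piece $\Lambda\cap[m,m']$, then $m\le p\le m'$.*

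*Proof.* For a row $N(x)$, the condition is a first-order formula in $x,p$. For an interval piece, test $m\le p\le m'$ and split the quantifier at $p$:
$$\exists e\,(e\sim m\wedge m\le e\le p\wedge W(e,p))\ \vee\ \exists e\,(e\sim m'\wedge p\le e\le m'\wedge W(e,p)).$$
Here $\sim$ means membership in the same set $\Lambda$, which is definable from noncrossing chords. Each disjunct has only two free variables, so Corollary 9 applies. ∎

### 4.3 The Translation

We enlarge the set of allowed targets step by step.

**Lemma 14.** *Let $T$ be an out-tree in a plane dag, and let $A$ be a vertex set disjoint from $T$. The following relation between $a\in A$ and $w\in T$ has bounded cost: some path from $a$ stays in $A$ until its last vertex, which is $w$ or an ancestor of $w$.*

*Proof.* Cut the sphere along $T$. The graph on $A$ becomes a disc dag, with one terminal for each arc from $A$ to $T$. Add an isolated terminal for each corner of $T$, and represent $w$ by one of its corners $p$.

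For a terminal $e$, let $I_e\ni e$ be the tour interval of the subtree of its vertex. We must decide whether $p\in I_e$ for some $e\in S(a)$. Lemma 13 does so, except for interval pieces with $p\notin[m,m']$. If $p>m'$, compare $p$ with the largest right end of an interval $I_e$ for $e$ in the piece. The case $p<m$ is symmetric. ∎

For the next two lemmas, let $G$ be a plane dag with a source $s$ on its outer face.

**Lemma 15.** *Fix $z$ with $s\leadsto z$. Reachability from arbitrary vertices to $z$-exposed vertices has bounded cost.*

*Proof.* Let $U$ be the set of vertices reached by $z$. Reachability within $U$ has bounded cost by Fact 2(5).

Let $a\notin U$ reach some $z$-exposed vertex. Among those it reaches, choose $w^*$ with inclusion-maximal shadow. Let $e(a)$ be the first vertex in $U$ on a fixed path from $a$ to $w^*$.

Suppose that $a\leadsto w$, where $w$ is $z$-exposed. If $a$ is in the outer face of $G[z,w]$, a path from $a$ to $w$ enters $U$ on the left or right path of $w$. Lemma 14, applied to the two trees with $A=V(G)\setminus U$, detects this.

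If $a$ is in a bounded face, then $e(a)\leadsto w$. Indeed, $e(a)$ would otherwise lie in that face. By Lemma 10(3), so would $w^*$, and $\operatorname{sh}(z,w^*)\subseteq\operatorname{sh}(z,w)$. The inclusion would be strict since $w^*\ne w$, contradicting maximality.

Each of these three conditions implies $a\leadsto w$ and has bounded cost. ∎

**Lemma 16.** *Reachability from arbitrary vertices to the vertices reached by $s$ has bounded cost.*

*Proof.* Given $b$, put $z_0=s$ and $z_{j+1}=\operatorname{top}(z_j,b)$, stopping at $b$. The prefixes of these sequences form a tree. Call $a$ *active* at $(z_0,\dots,z_j)$ if $a\not\leadsto z_j$ but $a\leadsto z_{j+1}$ for some child $(z_0,\dots,z_{j+1})$.

If $a\ne s$ reaches $b$, then $a$ is active at a prefix of the sequence of $b$ and reaches its next term. By Lemmas 1 and 15, it suffices to show that $a$ is active at no more than two nodes.

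Let $(z_0,\dots,z_{j+1})$ and $(z'_0,\dots,z'_{l+1})$ witness activity, with $j\le l$. For $i<j$, the vertex $z_{j+1}$ lies in $\operatorname{sh}(z_i,z_{i+1})$. A path to it from $a$ avoids $G[z_i,z_{i+1}]$, since $a\not\leadsto z_{i+1}$. So $a$ lies in a bounded face of this graph. The same holds for $G[z'_i,z'_{i+1}]$ when $i<l$.

If $i<j$ and $z_i=z'_i$, Lemma 10(3) gives
$$\operatorname{sh}(z_i,z'_{i+1})\subseteq\operatorname{sh}(z_i,z'_{l+1})\subseteq\operatorname{sh}(z_i,z_{i+1}).$$
The reverse inclusion is symmetric, so $z_{i+1}=z'_{i+1}$. Hence the sequences agree up to index $j$.

Suppose $l\ge j+2$. Then $a$, and with it $z_{j+1}$, lies in a bounded face of $G[z'_{j+1},z'_{j+2}]$. A path from $s$ to $z_{j+1}$ must meet this graph, so $z'_{j+1}\leadsto z_{j+1}$. Thus $G[z_j,z'_{j+1}]$ is a subgraph of $G[z_j,z_{j+1}]$. But $a$ and $z_{j+1}$ lie in a bounded face of that subgraph as well. This contradicts that $z_{j+1}$ is $z_j$-exposed.

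So the active nodes lie on one branch, and their depths differ by at most one. ∎

We will use the tree-cotree decomposition [11]. For a connected graph cellularly embedded with Euler genus $g>0$ and a rooted spanning tree, there are $g$ non-tree edges such that cutting along them and the root paths of their ends leaves a disc.

**Proposition 17.** *Reachability in dags of bounded Euler genus has bounded cost.*

*Proof.* We may treat components separately. Form the layers. Paths ending in $v_0$ need only unary tests. The sets $L_j\cup L_{j+1}$ are disjoint for $j$ of equal parity, so it suffices to treat each $j$ in (2).

If $G$ is planar, draw $G^j$ with its root on the outer face, and apply Lemma 16, reversing the arcs when $j$ is odd.

In general, $G^j$ has a spanning tree whose root paths each consist of at most two directed paths. By the tree-cotree decomposition, deleting the root and boundedly many paths leaves a planar dag. ∎

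## 5 Vortices and Surfaces

We first consider a dag $G=H\cup\Gamma$. Here $H$ is drawn in a disc and meets its boundary in $\Omega=\{\omega_1,\dots,\omega_n\}$, in this order. The graph $\Gamma$ is a vortex on $\Omega$ of bounded width, with bags $B_i$, and $V(H)\cap V(\Gamma)=\Omega$. Number the vertices of each $B_i$, starting with $\omega_i$. Let $W_{\alpha\beta}(i,j)$ say that vertex $\alpha$ of $B_i$ reaches vertex $\beta$ of $B_j$ in $G$.

**Lemma 18.** *Each relation $W_{\alpha\beta}$ is tame.*

*Proof.* For a path $Q$, let $W^Q$ be the part of $W_{\alpha\beta}$ witnessed by paths meeting $Q$. We first show that $W^Q$ is tame.

Let $f(v)$ be the first vertex of $Q$ reached by $v$. The preimages under $f$ of disjoint subpaths of $Q$ are disjoint and connected. Add a new undirected path $y_1\cdots y_n$, joining $y_i$ to vertex $\alpha$ of $B_i$. This increases the width of the vortex by at most two. An $N$-grid in the map $i\mapsto f(\text{vertex }\alpha\text{ of }B_i)$ would give a $K_{N,N}$ minor in the enlarged graph. By Fact 3, this map is tame. So is the corresponding map to the last vertex of $Q$ that reaches vertex $\beta$ of $B_j$. These two maps define $W^Q$.

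Now suppose that $W_{\alpha\beta}$ has a rank-$N$ division. Discard the vertices of $H$ not reached from $\Omega$ within $H$, which does not change $W_{\alpha\beta}$. Form a planar graph $H^+$ by adding the edges $\omega_i\omega_{i+1}$ and a root adjacent to all of $\Omega$. Extend the star at the root to a spanning tree by paths directed away from $\Omega$. Put weight one on one $\omega_i$ from each row interval.

In a planar graph with a rooted spanning tree, one can delete three root paths so that each remaining component has at most half the weight [23]. Each of these paths contains at most one $\omega_i$. Delete the corresponding bags from $G$ as well. Their indices cut $\{1,\dots,n\}$ into at most four intervals, each lying in one component of what remains of $H^+$.

Each remaining vertex or edge of $\Gamma$ belongs to bags of just one interval. Therefore, if $i$ and $j$ lie in intervals of different components, every path from $B_i$ to $B_j$ meets a deleted path or vertex.

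One interval contains at least $(N-3)/4$ whole column intervals. At least $N/2-3$ whole row intervals lie in other components. On these rows and columns, $W_{\alpha\beta}$ agrees with a union of boundedly many relations $W^Q$. This union is tame, so $N$ is bounded. ∎

**Lemma 19.** *Reachability in $G=H\cup\Gamma$ has bounded cost.*

*Proof.* Pairs within $\Gamma$ are covered by Lemma 18 and Corollary 9.

For $a\in H$, let $S(a)$ be the set of indices $i$ such that some path in $H$ from $a$ to $\omega_i$ has no other vertex in $\Omega$. These are the terminal sets of the disc dag obtained from $H$ by deleting the arcs leaving $\Omega$.

**Claim 20.** *Let $P$ be a path from $a\in H$ with the fewest vertices in $\Omega$ among paths with the same ends. Let $\omega_e$ be its first vertex in $\Omega$, and let $m\le e\le m'$ with $m,m'\in S(a)$. If $P$ meets a bag $B_i$ with $i\notin[m,m']$, then it meets $B_m\cup B_{m'}$.*

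*Proof of Claim 20.* Let $C$ be the union of two paths witnessing $m,m'\in S(a)$. The set $B_m\cup B_{m'}$ separates, in $\Gamma$, the bags indexed inside $[m,m']$ from the others. If $P$ avoids it, then after $\omega_e$ it passes through $H$ between a boundary vertex indexed inside this interval and one indexed outside. It thereby meets $C\setminus\Omega$. Following $C$ to that vertex bypasses $\omega_e$, which contradicts minimality. ∎

*Targets in the vortex.* Let $a\in H$, and let $b$ be vertex $\beta$ of $B_i$. Then $a\leadsto b$ iff, for some piece of $S(a)$, one of the following holds:

- The condition of Lemma 13 holds for $W_{1\beta}$ and $p=i$.
- The piece is an interval piece with ends $m,m'$, and $a\leadsto q\leadsto b$ for some $q\in B_m\cup B_{m'}$.

Both conditions are sufficient. For necessity, apply Claim 20 to the piece containing $e$. In the second condition, $a$ determines boundedly many candidates $q$, and $q\leadsto b$ is a query within $\Gamma$. So this case has bounded cost. Sources in the vortex are symmetric.

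*Both vertices outside the vortex.* Reachability within $H$ is covered by Proposition 17. Suppose that $a\leadsto b$ holds in $G$ but not in $H$. Define $S'(b)$ like $S(a)$, with arcs reversed. The vertices reached by $a$ in $H$ and those reaching $b$ in $H$ form disjoint connected sets. So $S(a)$ and $S'(b)$ are nonempty, disjoint, and noncrossing.

One of them therefore avoids the interval spanned by the other. By Claim 20 or its reverse, $a\leadsto q\leadsto b$ for some $q$ in a bag indexed by $\min S(a)$, $\max S(a)$, $\min S'(b)$, or $\max S'(b)$. Each candidate $q$ is determined by $a$ alone or by $b$ alone. The preceding case applies. ∎

*Proof of Proposition 5.* Delete the exceptional vertices. Paths within $G_0$ are covered by Proposition 17. Let $\Omega$ be the set of all boundary vertices of the vortices. For paths meeting a vortex, we need only those vertices of $G_0$ that reach $\Omega$, or are reached from it, within $G_0$. Discard the others.

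After adding at most $k$ handles, draw a new root adjacent to all of $\Omega$, so that the vortex boundaries appear around it one after another, each in its order. The drawn graph is connected. We may take its embedding to be cellular without changing the rotations or increasing the genus.

Extend the star at the root to a spanning tree, first by paths directed away from $\Omega$ and then by paths directed towards the part already built. Apart from the root, each root path consists of at most two directed paths and contains one vertex of $\Omega$.

If the genus is zero, remove a small disc around the root. Otherwise, cut the surface into a disc by the tree-cotree decomposition. Delete the boundedly many root paths involved, together with the bags indexed by their vertices in $\Omega$.

The cuts divide the edges at the root into intervals. Each interval appears, in order or reversed, at one corner of the disc. Sliding along these edges moves the remaining vertices of $\Omega$ to the boundary. Because the bags at the cuts were deleted, the portions of the vortices over different intervals are disjoint. Concatenate them into one vortex, replacing any deleted boundary vertex by a new isolated vertex. Lemma 19 now applies. ∎

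## 6 Applications to Labels and Boolean Dimension

### 6.1 Logarithmic Labels

We use heavy paths and alphabetic codes, as in [1]. Ordered items with positive weights $w_i$, of total weight $w$, have binary codewords of lengths at most $\log(w/w_i)+2$ that appear in the same lexicographic order [15].

*Proof of Theorem 4.* Contract the strongly connected components, whose vertices will share a label. This leaves a $K_h$-minor-free dag. Root a tree decomposition given by Fact 3.

In each torso, direct an edge from $u$ to $v$ if $u\leadsto v$, and drop edges with incomparable ends. Reachability in this dag is the restriction of $\leadsto$ to the bag. By Proposition 5, it has bounded cost.

Attach each vertex $a$ as a new leaf to the highest node whose bag contains it, and put $J_a=\{a\}$. For an old non-root node $c$, let $J_c$ be the intersection of its bag with that of its parent. Number each $J_c$. Let $n_c$ count the new leaves in the subtree of $c$, and discard nodes with $n_c=0$.

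For $a\ne b$, let $t$ be their lowest common ancestor, with children $c$ and $c'$ towards $a$ and $b$. Considering the first and last vertex of a path in the bag of $t$ gives
$$a\leadsto b\iff\exists u\in J_c\ \exists v\in J_{c'}:\ a\leadsto u\leadsto v\leadsto b.\tag{3}$$

The subset of $J_c$ reached by $a$ determines the corresponding subset at the parent of $c$, through one of boundedly many maps depending only on $c$. Record this map as a color of $c$. Then "$a$ reaches vertex $\alpha$ of $J_c$" is an MSO-definable relation between $a$ and $b$. By Fact 2(4) and Corollary 9, it has bounded cost. We store its truth table and the ranks of its comparison values in $O(\log n)$ bits per vertex. The tests $v\leadsto b$ are symmetric.

It remains to evaluate $u\leadsto v$. For each comparison at $t$, weight each value by the sum of $n_c$ over the children $c$ such that a vertex of $J_c$ takes this value. The total weight is $O(n_t)$. Encode the values of positive weight alphabetically. The *record* of $c$ lists the codewords for all vertices of $J_c$ and has length $O(1+\log(n_t/n_c))$. The records of $c$ and $c'$, with the truth table at $t$, decide all tests $u\leadsto v$ in (3).

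Call a child $c$ of $t$ *heavy* if $n_c>n_t/2$, and *light* otherwise. Edges to heavy children form heavy paths. For each light node $c$ on the way from the root to $a$, with parent $t$, the label of $a$ has an entry containing:

- an alphabetic codeword for $t$ along its heavy path, where nodes are weighted by the number of leaves below their light children;
- a codeword for $c$ among its siblings, weighted by their numbers of leaves;
- the record of $c$, the record of the heavy child of $t$ if there is one, and the truth table at $t$.

Let $c_0$ be the top of the heavy path of $t$. It is the preceding light node or the root. Since $n_{c_0}/n_c\ge2$, the entry has length $O(\log(n_{c_0}/n_c))$, even when made self-delimiting. These lengths telescope to $O(\log n)$.

Equal labels mean $a=b$. Otherwise, the decoder finds the first entry in which the labels differ, or which only one of them has. If both entries name the same node $t$, it is the lowest common ancestor, and each entry supplies one record. If not, the higher node, or the only one, is the lowest common ancestor. The other vertex lies below its heavy child, so that entry supplies both records. The decoder now evaluates (3). ∎

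### 6.2 Boolean Dimension

A comparison may assign different values to an element in its two roles, which Boolean dimension does not allow. For twin-width, closure under substitution removes this difference.

**Theorem 21.** *For every relation $R$ of bounded twin-width on $V$, boundedly many linear orders on $V$ determine $R$ on pairs of distinct elements. In particular, posets of bounded twin-width have bounded Boolean dimension.*

*Proof.* Relate two distinct infinite words over $V$ if $R$ holds at their first difference. Finite restrictions of this relation $R^\omega$ have bounded twin-width, as one can contract the innermost copies of $V$ first. By Corollary 9 and compactness, $R^\omega$ has bounded cost.

A set of words is *dense below* a finite word $w$ if every finite extension of $w$ is a prefix of one of its members. If such a set is split into finitely many parts, one part is dense below some extension of $w$. Choose $w$ and sets $A,B$ dense below it so that $R^\omega$ has the least possible cost $d$ on $A\times B$. Let $f_i,g_i$ be the corresponding functions.

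For every finite set $\Theta$ of values and every extension $w'$ of $w$, there are $a\in A$ and $b\in B$ extending $w'$ such that, for all $i$, the values $f_i(a)$ and $g_i(b)$ compare alike with each member of $\Theta$. To see this, pass to subsets of $A$ and $B$, dense below a common extension of $w'$, on which all these outcomes are constant. A disagreement would make the $i$-th comparison constant, contradicting minimality.

Enumerate $V$. For each $v$ in turn, choose such words $a_v,b_v$ extending $wv$, where $\Theta$ consists of the values of all earlier choices. For $u$ earlier than $v$,
$$f_i(a_u)\le g_i(b_v)\iff f_i(a_u)\le f_i(a_v),$$
$$f_i(a_v)\le g_i(b_u)\iff g_i(b_v)\le g_i(b_u).$$
So the enumeration and $2d$ total preorders on $V$ determine $R$. Each preorder is determined by two linear orders. For posets, adding the reverse enumeration detects the diagonal. ∎

**Corollary 22.** *Posets with $n$ elements and a $K_h$-minor-free cover graph have Boolean dimension $O_h(\log\log n)$.*

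*Proof.* We evaluate (3). At a node $t$, we need boundedly many comparisons $f(c)\le g(c')$ between distinct children. Perturb the values so that no $f$-value equals a $g$-value. Divide the children into two types according to whether $g(c)<f(c)$.

Within one type, the comparison is an interval order, or the complement of the converse of one. Interval orders on at most $n$ elements are intersections of $O(\log\log n)$ linear orders [14]. Between the types, one linear order for each direction suffices.

Combine the corresponding orders at all nodes lexicographically into orders on the leaves. The types of $c,c'$, the truth table at $t$, and the other tests in (3) are MSO-definable in the colored tree. Theorem 21 covers them with boundedly many further orders. ∎

## 7 Conclusion

Every proper minor-closed class admits reachability labels of asymptotically optimal length. The proof rests on the interval structure of paths across a disc and on a decomposition of bounded twin-width relations into relations of bounded clique-width. For undirected graphs, the pieces in Theorem 6 are symmetric. Together with [5], the decomposition therefore also recovers the polynomial $\chi$-boundedness of bounded twin-width graphs proved in [9].

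We have not decided whether the bound in Corollary 22 can be made constant. The only loss occurs where a comparison is converted into linear orders. We have also made no attempt to optimize the constants or the time needed to compute the labels.
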